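# Min-Oo's conjecture for isoperimetric boundaries, in all dimensions and without Ricci bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eichmair proved Min-Oo's hemisphere conjecture for three-manifolds of positive Ricci curvature whose boundary is isoperimetric in the double. We remove both the Ricci assumption and the restriction on the dimension. We also weaken the isoperimetric assumption to a mountain-pass condition. The main step is a local scalar curvature rigidity theorem near a minimal sphere.

## 1. Introduction

Throughout, $n=m+1\ge 3$, $R$ is the scalar curvature, $S^k$ is the unit round sphere, $|\Sigma|$ is the area of a hypersurface, and $\omega=|S^m|$. Ambient manifolds are connected.

### Known results

Min-Oo conjectured that a compact $n$-manifold with $R\ge n(n-1)$ and totally geodesic boundary isometric to $S^{n-1}$ is the hemisphere $S^n_+$. Brendle, Marques and Neves [BMN] gave counterexamples for every $n\geq 3$, including some that are round near the boundary. So an additional hypothesis is needed. Eichmair [E] proved two statements.

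* **(E1)** Let $M^3$ be compact and orientable, with $R\ge6$, $\operatorname{Ric}>0$, and totally geodesic boundary of area at least $4\pi$. If $\partial M$ is isoperimetric in the double, then $M=S^3_+$.
* **(E2)** If $M^3$ is closed, with $R\ge 6$ and $\operatorname{Ric}>0$, then all isoperimetric surfaces have area less than $4\pi$ unless $M=S^3$.

The strongest related results I know are the following.

* Marques and Neves [MN1] proved that a three-sphere with $R\ge6$ and $\operatorname{Ric}>0$ has width at most $4\pi$, with equality only for $S^3$. Their Ricci assumption serves to exclude stable minimal spheres. Without it the width can be arbitrarily large [Mon].
* In dimension three, $R\geq 6$ gives rigidity if *every* closed embedded minimal surface has area at least $4\pi$ ([So]; see also [MN1, MN2]). Rigidity for a single stable constant mean curvature sphere of area $4\pi$ is known when $\operatorname{Ric}\ge2$ [P].
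* In all dimensions, Min-Oo's conjecture holds if $\operatorname{Ric}\ge n-1$ [HW2], in the locally conformally flat case [HW1, Sp], for certain hypersurfaces [HuW], and near the round metric under a volume constraint [MT]. An analogue for small caps is proved in [ZZ].

### New results

**Theorem A.** *Let $(M^n,g)$, $n\geq 3$, be smooth and compact, with $R\ge n(n-1)$ and totally geodesic boundary. Assume that $\partial M$ is isometric to $S^{n-1}$. If $n=3$, assume only that $\partial M$ is a topological sphere of area at least $4\pi$. If $\partial M$ is isoperimetric in the double of $M$, then $M$ is isometric to $S^n_+$.*

This contains (E1). Indeed, under the hypotheses of (E1) the double has $b_1=0$. Hence $\partial M$ is connected, and $b_1(M)=0$ because $M$ is a retract of its double. As $M$ is orientable, $\partial M$ is a sphere.

Theorem A follows from two more general results. In them we allow $C^{2,1}$ metrics, which is the regularity of the doubled metric.

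Call a closed, embedded, two-sided minimal hypersurface $\Sigma$ **equatorial** if it is isometric to $S^{n-1}$, or if $n=3$ and it is a topological sphere of area at least $4\pi$. If $R\ge n(n-1)$, there is $t>0$ such that its parallel hypersurfaces $\Sigma^s$, $0<|s|\le t$, lie in a tubular neighbourhood and have area less than $|\Sigma|$ (see §2). Co-orient them by $\partial_s$.

A **bypass** of $\Sigma$ is a $C^1$-continuous path of embedded co-oriented $C^1$ hypersurfaces from $\Sigma^{-t}$ to $\Sigma^t$, all of area less than $|\Sigma|$. Its existence does not depend on $t$. We say that $\Sigma$ has **small bypasses** if, for every $\varepsilon>0$ and some $t$, it has a bypass consisting of graphs over $\Sigma$ of $C^1$ norm less than $\varepsilon$.

**Theorem B (local rigidity).** *Let $\Sigma$ be equatorial in a manifold, not necessarily complete, with $R\ge n(n-1)$. Suppose that $\Sigma$ does not have small bypasses. Then a neighbourhood of $\Sigma$ is isometric to a neighbourhood of a great sphere in $S^n$, with $\Sigma$ corresponding to the great sphere.*

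Along a small bypass, the signed volume between the graph and $\Sigma$ changes sign. So Theorem B applies whenever $\Sigma$ minimizes area among $C^1$-close graphs enclosing the same volume.

**Theorem C (global rigidity).** *Let $M^n$ be closed with $R\ge n(n-1)$, and let $\Sigma=\partial\Omega$ be equatorial. If $\Sigma$ has no bypass, then $M=S^n$ and $\Sigma$ is a great sphere.*

**Corollary D.** *Let $(M^n,g)$ be smooth and closed with $R\ge n(n-1)$. Let $\Sigma$ be a smooth component of the boundary of an isoperimetric region. Suppose that $\Sigma$ is isometric to a round sphere of radius at least $1$, or that $n=3$ and $\Sigma$ is a topological sphere of area at least $4\pi$. Then $M=S^n$.*

Define the width by $W(M)=\inf\sup_s\operatorname{Per}(\Omega_s)$, where the infimum is over $L^1$-continuous paths of sets from $\emptyset$ to $M$.

**Corollary E.** *Let $M^n$ be closed with $R\ge n(n-1)$ and $\operatorname{Ric}>0$. If $\Sigma\subset M$ is equatorial, then $W(M)<|\Sigma|$ unless $M=S^n$.*

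Corollary D removes the Ricci assumption from (E2) for spheres. Corollary E is a version of the Marques–Neves rigidity statement in all dimensions.

**Scope.** The examples of [BMN] show that the hypothesis of Theorem B cannot give global rigidity. For $n\ge4$ there is no area bound as in (E2). Indeed, for small fixed $r$, the products $S^2(r)\times S^{n-2}(L)$ have $\operatorname{Ric}>0$ and $R\geq n(n-1)$. By Buser's inequality, their half-volume isoperimetric hypersurfaces have area at least $cL^{n-3}$. In dimension three we make no claim about surfaces of positive genus.

**Method.** As in [CG, BBN], we deform $\Sigma$, show that the deformed hypersurfaces are totally geodesic, and finish by a connectedness argument. Here the deformation is an $n$-parameter family modelled on tilted equators. For $n=3$ we use Hersch's test functions [He, CY] and the maximum principle in the parameter space. For $n\ge4$, Lemma 5 replaces the Gauss–Bonnet theorem. Its proof uses the divergence-free gauge and the expansion of scalar curvature, as in [Eb, FM, BM].

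## 2. A family of hypersurfaces near $\Sigma$

In §§2–5 we assume the hypotheses of Theorem B. Write $\bar\gamma$ and $\sigma$ for the metric and measure of $S^m\subset\mathbb R^n$, and $x$ for the position vector. Unmarked norms $\|\cdot\|$ are $L^2$ norms on $S^m$. Positive constants $c,C$ may change from line to line.

Consider a hypersurface with induced metric $\gamma$, measure $\mu$, unit normal $\nu$, second fundamental form $A$ and mean curvature $H$. Put
$$q=|A|^2+\operatorname{Ric}(\nu,\nu),\qquad E=\tfrac12\big(R-n(n-1)+|A|^2+H^2\big)\ge0,$$
$$Q(f)=\int\big(|\nabla f|^2-qf^2\big)\,d\mu,\qquad P_\gamma(f)=\int\Big(|\nabla f|^2+\tfrac12\big(R_\gamma-m(m+1)\big)f^2\Big)d\mu .$$
The Gauss equation gives $q=E+\frac12(m(m+1)-R_\gamma)$. Hence
$$Q(f)=P_\gamma(f)-\int Ef^2\,d\mu. \tag{1}$$
If $\Sigma$ is isometric to $S^m$, then $q=m+E$. If $n=3$, then $\int_\Sigma q\ge3|\Sigma|-4\pi$. In both cases $Q(1)<0$ on $\Sigma$.

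Fix $0<\alpha<\beta<1$. By elliptic regularity $\Sigma$ is $C^{3,\beta}$. Choose a $C^{3,\beta}$ tubular chart $\Sigma\times(-\delta,\delta)$ with $\partial_t=\nu$ along $\Sigma$. For smooth $g$ one can use the normal exponential map; in general one mollifies $\nu$ at scale $t$. In this chart $g$ is $C^{2,\beta}$, and the area of the graph of $u$ satisfies
$$\mathcal A(u)=|\Sigma|+\tfrac12Q(u)+o(\|u\|_{C^1}^2). \tag{2}$$

The parallel hypersurface $\Sigma^t$ is the graph of $t+o(t)$, with the error measured in $C^1$. By (2), for small $t\neq0$ the segment from this function to the constant $t$ consists of graphs of area less than $|\Sigma|$. So we may use small constants $\pm\varepsilon$ as the endpoints of a bypass.

**Lemma 1.** *We have $|\Sigma|=\omega$. There is a conformal identification of $\Sigma$ with $S^m$, isometric if $n\ge4$, under which*
$$Q(f)=\int_{S^m}\big(|\nabla f|_{\bar\gamma}^2-mf^2\big)\,d\sigma. \tag{3}$$

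*Proof.* If $Q$ had index at least two, there would be $f\in C^1$ with $Q(f)<0$ and $Q(f,1)=0$. By (2), the paths $\varepsilon(-\cos s+f\sin s)$, $0\le s\le\pi$, would give small bypasses. So $Q$ has index one.

Let $n\ge4$. Then $Q(\ell)\le-\int E\ell^2$ for every affine function $\ell$ of $x$. Since the index is one, $E\equiv0$, and (3) follows.

Let $n=3$, and let $\psi>0$ be the first eigenfunction of $Q$. Hersch's lemma gives a conformal diffeomorphism $x:\Sigma\to S^2$ with $\int\psi x\,d\mu=0$. Then $Q(x_i)\ge0$ for each $i$. By (1) and Gauss–Bonnet,
$$\sum_iQ(x_i)=8\pi+4\pi-3|\Sigma|-\int E\,d\mu\le0.$$
So $|\Sigma|=4\pi$ and $\Delta x+qx=0$. Since also $\Delta x+|\nabla x|^2x=0$, we get $q\,d\mu=|\nabla x|^2d\mu=2\,x^*d\sigma$. Conformal invariance of the Dirichlet integral gives (3). ∎

Make this identification, which is of class $C^{3,\beta}$. Write the ambient volume element as $J(x,t)\,dt\,d\sigma$. Put $y=x/J$, an $\mathbb R^n$-valued function on the tube. Then
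$$D\mathcal A(u)v=\int\mathcal H(u)\,v\,d\sigma,\qquad \mathcal H(u)=J(\cdot,u)H_u .$$
The coefficients of the quasilinear operator $\mathcal H$ are $C^{1,\beta}$. Since $\alpha<\beta$, the map $\mathcal H:C^{2,\alpha}\to C^{0,\alpha}$ is $C^1$ near $0$. By (3), $D\mathcal H(0)=-\Delta_{\bar\gamma}-m$. Its kernel and cokernel are spanned by $x_1,\dots,x_n$.

The implicit function theorem therefore gives a $C^1$ map $a\mapsto(u_a,b(a))\in C^{2,\alpha}\times\mathbb R^n$, defined for small $a\in\mathbb R^n$ and vanishing at $0$, such that
$$\mathcal H(u_a)=b(a)\cdot x,\qquad\int u_a\,x\,d\sigma=a,\qquad D_\xi u_a\big|_{a=0}=\frac n\omega\,\xi\cdot x. \tag{4}$$

Let $\Sigma_a$ be the graph of $u_a$, with metric $\gamma_a$ and measure $\mu_a$ regarded as objects on $S^m$. Its mean curvature is $H=b(a)\cdot y$. Schauder estimates bound $u_a$ in $C^{3,\beta}$. By interpolation, $a\mapsto\gamma_a$ is continuous into $C^{2,\alpha}$.

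Set $F(a)=|\Sigma_a|$. By (4), $\nabla F=b$, so $F$ is $C^2$.

**Lemma 2.** *For all small $a$, $F(a)\ge F(0)=\omega$.*

*Proof.* The function $t\mapsto\mathcal A(u_a+t)$ has derivative $\int b\cdot x\,d\sigma=0$ at $t=0$. It is strictly concave for small $a$ and $t$, because $Q(1)<0$.

Suppose that $a_j\to0$ and $F(a_j)<\omega$. Fix a small $\varepsilon>0$. For large $j$, the graphs of $u_{a_j}+t$, $|t|\le\varepsilon$, have area less than $\omega$. So do the graphs of $su_{a_j}\pm\varepsilon$, $0\le s\le1$, because $\mathcal A(\pm\varepsilon)<\omega$. Together these paths give small bypasses, a contradiction. ∎

For $\xi\in\mathbb R^n$, let $\varphi_\xi=(D_\xi u_a)\langle\partial_t,\nu\rangle$ be the normal speed of $\Sigma_a$ in the direction $\xi$. Put
$$d\sigma_a=J^{-1}d\mu_a,\qquad\pi_af=\int fx\,d\sigma_a=\int fy\,d\mu_a .$$
We have $\varphi_\xi\,d\sigma_a=(D_\xi u_a)\,d\sigma$, so $\pi_a\varphi_\xi=\xi$ by (4).

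Define $\kappa_a\in\mathbb R^n$ by $\kappa_a\cdot\xi=\int\varphi_\xi\,d\sigma_a$, and put $d\rho_a=(1-\kappa_a\cdot x)\,d\sigma_a$. By (4), $\kappa_0=0$. Thus the densities of $\sigma_a$ and $\rho_a$ with respect to $\sigma$ tend uniformly to $1$ as $a\to0$. Call $f$ **balanced** if $\int f\,d\rho_a=0$.

**Lemma 3.** *Let $a$ be small, let $f\in H^1(\Sigma_a)$ be balanced, and let $\xi=\pi_af$. Then*
$$D^2F(\xi,\xi)+\nabla F\cdot\!\int f^2\,\partial_\nu y\,d\mu_a\ \le\ P_{\gamma_a}(f)-\int Ef^2d\mu_a-c\|f-\varphi_\xi\|^2. \tag{5}$$

*Proof.* On $\Sigma_a$ define
$$B_a(f)=Q(f)-\int(b\cdot\partial_\nu y)f^2\,d\mu_a .$$
Differentiate the identity $H-b\cdot y=0$ in the direction $\xi$. The tangential part of the variation contributes nothing, and we obtain
$$-\Delta\varphi_\xi-(q+b\cdot\partial_\nu y)\varphi_\xi=(D_\xi b)\cdot y .$$
Hence $B_a(\varphi_\xi,w)=D^2F(\xi,\pi_aw)$ for all $w$.

Take $w=f-\varphi_\xi$. Then $\pi_aw=0$, so
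$$B_a(f)=D^2F(\xi,\xi)+B_a(w).$$
Also $\int w\,d\sigma_a=\int f\,d\rho_a=0$. Thus $w$ is orthogonal in $L^2(\sigma_a)$ to all affine functions of $x$.

By (3), $B_0$ is $H^1$-coercive on the $L^2(\sigma)$-orthogonal complement of the affine functions. The forms and the constraints depend continuously on $a$. Therefore $B_a(w)\ge c\|w\|^2$ for small $a$. Now use (1). ∎

## 3. Dimension three

Let $n=3$. We show that $E\equiv0$ on $\Sigma_a$ for all small $a$.

Uniformization depends continuously on the conformal structure [AB]. So there are conformal diffeomorphisms $\phi^a:(S^2,\gamma_a)\to(S^2,\bar\gamma)$ that converge uniformly to the identity as $a\to0$.

We may assume that their components are balanced. To see this, let $M_z$, $z\in\mathbb R^3$, be the time-one flow of the conformal field $\nabla(z\cdot x)$. The map $z\mapsto\int M_z\,d\sigma$ has a nondegenerate zero at $0$. By degree theory, the uniformly close map $z\mapsto\int M_z\circ\phi^a\,d\rho_a$ has a zero $z_a$, with $z_a\to0$. Replace $\phi^a$ by $M_{z_a}\circ\phi^a$.

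By Gauss–Bonnet and Lemma 2,
$$\sum_iP_{\gamma_a}(\phi_i^a)=12\pi-3F(a)\le0.$$
Put $\xi_i(a)=\pi_a\phi^a_i$. Summing (5) over $i$ gives
$$\sum_iD^2F(\xi_i,\xi_i)+\nabla F\cdot\!\int\partial_\nu y\,d\mu_a\le-\int E\,d\mu_a\le0. \tag{6}$$

As $a\to 0$, the vectors $\xi_i(a)$ converge to $4\pi/3$ times the standard basis. So near $0$ the left side of (6) is a uniformly elliptic operator with bounded coefficients, applied to $F$. By Lemma 2, $F$ has an interior minimum at $0$. Hopf's strong maximum principle shows that $F$ is constant near $0$. Then (6) gives $E\equiv0$. We have proved:

$$\text{If } n=3 \text{ and } a \text{ is small, then } \Sigma_a \text{ is totally geodesic and } R=6 \text{ along } \Sigma_a. \tag{7}$$

## 4. Dimensions $n\ge4$

In Lemmas 4 and 5, covariant derivatives, traces and divergences refer to $\bar\gamma$ unless marked otherwise.

### 4.1. The gauge

**Lemma 4.** *For each metric $\gamma$ close to $\bar\gamma$ in $C^{2,\alpha}$, there is a $C^{3,\alpha}$ diffeomorphism $\Phi$ of $S^m$ such that*
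$$\gamma=\Phi^*(\bar\gamma+h),\qquad\operatorname{div}h=0.$$
*The map $\Phi$ depends continuously on $\gamma$ and is the identity for $\gamma=\bar\gamma$. Moreover, every diffeomorphism $\Psi$ in a fixed small $C^1$ neighbourhood of the identity satisfies*
$$\|h\|\le C\|\Psi^*\gamma-\bar\gamma\|. \tag{8}$$

*Proof.* For a $C^1$-small tangent field $X$, put $\Phi_X=\sqrt{1-|X|^2}\,x+X$. Then
$$\Phi_X^*\bar\gamma=\bar\gamma+L_X\bar\gamma+O(|X|^2+|\nabla X|^2). \tag{9}$$
Let $\mathcal K$ be the space of Killing fields. The operator $X\mapsto\operatorname{div}L_X\bar\gamma$ is elliptic and self-adjoint, with kernel $\mathcal K$.

The map $(X,\gamma)\mapsto\operatorname{div}_{\Phi_X^*\bar\gamma}\gamma$ is smooth from $C^{3,\alpha}\times C^{2,\alpha}$ to $C^{1,\alpha}$ near $(0,\bar\gamma)$. Its $X$-derivative there is $-\operatorname{div}L_X\bar\gamma$. So the implicit function theorem gives $X\perp\mathcal K$ and $K\in\mathcal K$, depending continuously on $\gamma$, with
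$$\operatorname{div}_{\Phi_X^*\bar\gamma}\gamma=K^\flat.$$
Pair this equation with $\Phi_X^*K$, which is a Killing field of $\Phi_X^*\bar\gamma$, and integrate:
$$\int\langle K,\Phi_X^*K\rangle\,\Phi_X^*d\sigma=0.$$
Since $\mathcal K$ is finite dimensional and $\Phi_X$ is $C^1$-close to the identity, $K=0$. Take $\Phi=\Phi_X$.

To prove (8), put $\Theta=(\Phi\circ\Psi)^{-1}$. Then
$$\Theta^*(\Psi^*\gamma-\bar\gamma)=\bar\gamma+h-\Theta^*\bar\gamma.$$
Choose a rotation $O$ that minimizes $\|O\Theta-x\|$. It is close to the identity, so $O\Theta=\Phi_Z$ for a $C^1$-small field $Z$. The first-order condition for $O$ says that $Z\perp\mathcal K$.

Korn's inequality gives $\|Z\|_{H^1}\le C\|L_Z\bar\gamma\|$. So the error term in (9) for $Z$ has $L^2$ norm at most $\frac12\|L_Z\bar\gamma\|$. Since $\operatorname{div}h=0$, the tensors $h$ and $L_Z\bar\gamma$ are $L^2$-orthogonal. Therefore
$$\|\bar\gamma+h-\Theta^*\bar\gamma\|\ge\big(\|h\|^2+\|L_Z\bar\gamma\|^2\big)^{1/2}-\tfrac12\|L_Z\bar\gamma\|\ge\tfrac12\|h\|.$$
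Pullback by $\Theta$ changes $L^2$ norms by a bounded factor, so (8) follows. ∎

### 4.2. An intrinsic estimate

The essential feature of the next estimate is that no derivative of $h$ appears on its right side.

**Lemma 5.** *There are $\varepsilon_0,C>0$, depending only on $m$, with the following property. Let $\gamma=\bar\gamma+h$ be a $C^2$ metric with*
$$\operatorname{div}h=0,\qquad|h|\le\varepsilon_0,\qquad\operatorname{Vol}(\gamma)\ge\omega.$$
*Write $d\mu_\gamma=\theta\,d\sigma$. Then every affine function $\ell=\ell_0+\eta\cdot x$ satisfies*
$$P_\gamma(\ell/\theta)\le C(\ell_0^2+|\eta|^2)\,\|h\|^2 .$$

*Proof.* Normalize so that $\ell_0^2+|\eta|^2=1$. Put $f=\ell/\theta$ and $\tau=\operatorname{tr}h$. Let $\mathcal R$ denote any function satisfying
$$|\mathcal R|\le C\big(|h|^2+|\ell||h||\nabla h|+\ell^2|h||\nabla h|^2\big).$$
Integrals are taken with respect to $\sigma$ unless marked otherwise.

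*The gradient term.* We have
$$\theta=1+\tfrac12\tau+O(|h|^2),\qquad\nabla\log\theta=\tfrac12\nabla\tau+O(|h||\nabla h|),$$
and $df=\theta^{-1}(d\ell-\ell\,d\log\theta)$. Hence
$$\theta|df|_\gamma^2=(1-\tfrac12\tau)|\nabla\ell|^2-h(\nabla\ell,\nabla\ell)-\ell\langle\nabla\ell,\nabla\tau\rangle+\tfrac14\ell^2|\nabla\tau|^2+\mathcal R. \tag{10}$$

*The curvature term.* The difference of the two Levi-Civita connections is
$$T^k_{ij}=\tfrac12\gamma^{kl}(\nabla_ih_{jl}+\nabla_jh_{il}-\nabla_lh_{ij}).$$
Put $V^k=\gamma^{ij}T^k_{ij}-\gamma^{ik}T^j_{ji}$. Tracing the formula for the difference of the Ricci tensors gives
$$R_\gamma=(m-1)\operatorname{tr}_\gamma\bar\gamma+\operatorname{div}_\gamma V+S,\qquad S=\gamma^{ij}\big(T^k_{il}T^l_{kj}-T^k_{kl}T^l_{ij}\big).$$
Because $\operatorname{div}h=0$,
$$V=-\nabla\tau+O(|h||\nabla h|),$$
$$S=-\tfrac14|\nabla h|^2+\tfrac14|\nabla\tau|^2+\tfrac12\nabla_ih_{jk}\nabla_jh_{ik}+O(|h||\nabla h|^2).$$

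We treat the three parts of $R_\gamma$ in turn. Since $\operatorname{tr}_\gamma\bar\gamma=m-\tau+O(|h|^2)$,
$$\tfrac12\big((m-1)\operatorname{tr}_\gamma\bar\gamma-m(m+1)\big)f^2\theta=(-m+\tfrac12\tau)\ell^2+\mathcal R. \tag{11}$$
Integration by parts gives
$$\tfrac12\int f^2\operatorname{div}_\gamma V\,d\mu_\gamma=-\int\theta f\,df(V)=\int\Big(\ell\langle\nabla\ell,\nabla\tau\rangle-\tfrac12\ell^2|\nabla\tau|^2+\mathcal R\Big). \tag{12}$$
Commuting derivatives and using $\operatorname{div}h=0$ gives $\nabla_i\nabla_jh_{ik}=O(|h|)$. So
$$\int\ell^2\nabla_ih_{jk}\nabla_jh_{ik}=-\int\big(2\ell\,\nabla_i\ell\,h_{jk}\nabla_jh_{ik}+\ell^2h_{jk}\nabla_i\nabla_jh_{ik}\big)=\int\mathcal R.$$
Consequently
$$\tfrac12\int f^2S\,d\mu_\gamma=\int\Big(\tfrac18\ell^2\big(|\nabla\tau|^2-|\nabla h|^2\big)+\mathcal R\Big). \tag{13}$$

Combining (10)–(13) and using $\int(|\nabla\ell|^2-m\ell^2)=-m\omega\ell_0^2$, we get
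$$P_\gamma(f)=-m\omega\ell_0^2+\Lambda-\tfrac18\int\ell^2\big(|\nabla h|^2+|\nabla\tau|^2\big)+\int\mathcal R, \tag{14}$$
where
$$\Lambda=\int\Big(\tfrac12\tau(\ell^2-|\nabla\ell|^2)-h(\nabla\ell,\nabla\ell)\Big).$$

*The linear term.* Put $\lambda=\eta\cdot x$. Then $\nabla^2\lambda=-\lambda\bar\gamma$ and $\lambda^2+|\nabla\lambda|^2=|\eta|^2$. From $\operatorname{div}h=0$ we obtain
$$\int\lambda\tau=-\int\langle h,\nabla^2\lambda\rangle=0,\qquad\int h(\nabla\lambda,\nabla\lambda)=\int\lambda^2\tau.$$
Therefore
$$\Lambda=\tfrac12(\ell_0^2-|\eta|^2)\int\tau=(\ell_0^2-|\eta|^2)\big(\operatorname{Vol}(\gamma)-\omega\big)+O(\|h\|^2).$$
For small $\varepsilon_0$ we have $0\le\operatorname{Vol}(\gamma)-\omega\le m\omega$. Hence $-m\omega\ell_0^2+\Lambda\le C\|h\|^2$.

*The error term.* For small $\varepsilon_0$, Young's inequality gives
$$|\mathcal R|\le\tfrac18\ell^2|\nabla h|^2+C|h|^2.$$
Inserting the last two bounds in (14) proves the lemma. ∎

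### 4.3. A differential inequality along curves

Let $n\ge4$, so that $\gamma_0=\bar\gamma$. Lemma 4 applied to $\gamma_a$ gives $\Phi_a$ and $h_a$. Let $\theta_a$ be the volume density of $\bar\gamma+h_a$.

For affine $\ell$, put $f=(\ell/\theta_a)\circ\Phi_a$. The linear map
$$\ell\longmapsto\Big(\int f\,d\rho_a,\ \pi_af\Big)\in\mathbb R\times\mathbb R^n$$
depends continuously on $a$ and is invertible at $a=0$. So for small $a$ and every $\xi$, there is a unique balanced function $f_{a,\xi}$ of this form with $\pi_af_{a,\xi}=\xi$. By Lemmas 2 and 5,
$$P_{\gamma_a}(f_{a,\xi})\le C|\xi|^2\|h_a\|^2.$$

Define
$$\Gamma(a,\xi)=\int f_{a,\xi}^2\,\partial_\nu y\,d\mu_a\in\mathbb R^n.$$
This map is continuous, and $|\Gamma(a,\xi)|\le C|\xi|^2$. Since $|A|^2\le2E$ and $A$ is uniformly bounded,
$$\|\varphi_\xi A\|^2\le C\int Ef_{a,\xi}^2\,d\mu_a+C\|f_{a,\xi}-\varphi_\xi\|^2.$$
Thus Lemma 3 gives
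$$D^2F(\xi,\xi)+\nabla F\cdot\Gamma(a,\xi)\le C|\xi|^2\|h_a\|^2-c\|\varphi_\xi A\|^2. \tag{15}$$

Fix a small $a_1\ne0$. There is a $C^2$ curve $a:[0,1]\to\mathbb R^n$ with
$$\ddot a=\Gamma(a,\dot a),\qquad a(0)=0,\qquad a(1)=a_1,\qquad|\dot a-a_1|\le\tfrac12|a_1|.$$
Indeed, consider the closed convex set of $C^1$ curves that satisfy the last three conditions. Send such a curve $a$ to the solution $z$ of $\ddot z=\Gamma(a,\dot a)$ with the same endpoints. Since $|\ddot z|\le C|a_1|^2$, this is a continuous compact self-map of the set when $a_1$ is small. Schauder's fixed point theorem gives the curve.

Along this curve, the left side of (15) with $\xi=\dot a$ equals $\frac{d^2}{ds^2}F(a(s))$. Write $\varphi_s$ and $A_s$ for the normal speed and second fundamental form of $\Sigma_{a(s)}$, and set
$$N(s)=\int_0^s\|\varphi_rA_r\|^2\,dr.$$

Let $Y_s$ be the tangential part of the velocity of the graph parametrization of $\Sigma_{a(s)}$, regarded as a field on $S^m$. It satisfies $\|Y_s\|_{C^2}\le C|a_1|$. So the flow $\Psi_s$ of $-Y_s$ stays $C^1$-close to the identity. After reparametrization by $\Psi_s$ the motion is normal, and hence
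$$\partial_s\big(\Psi_s^*\gamma_{a(s)}\big)=\Psi_s^*(2\varphi_sA_s).$$
Integrate this identity, starting from $\gamma_0=\bar\gamma$. By (8) and the Cauchy–Schwarz inequality,
$$\|h_{a(s)}\|^2\le C\,N(s). \tag{16}$$

Now (15) becomes
$$\frac{d^2}{ds^2}F(a(s))\le C|a_1|^2N(s)-cN'(s),$$
with constants independent of $a_1$. The function $N$ is nondecreasing, $N(0)=0$, and $\nabla F(0)=0$. For small $a_1$, integration therefore gives
$$\frac d{ds}F(a(s))\le\big(C|a_1|^2-c\big)N(s)\le-\frac c2N(s).$$
But $F(a_1)\ge F(0)$ by Lemma 2. Hence $N\equiv0$.

It follows that $\varphi_1A_1=0$, and (16) gives $h_{a_1}=0$. By (4), $\varphi_1/|\dot a(1)|$ is $C^1$-close to $\frac n\omega\,\xi\cdot x$ for a unit vector $\xi$. So its zero set is nowhere dense, and $A_1=0$. We have proved the following for $a\neq 0$, and it holds at $a=0$ by continuity:

$$\text{If } n\ge4 \text{ and } a \text{ is small, then } \Sigma_a \text{ is totally geodesic and isometric to } S^m. \tag{17}$$

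## 5. Proof of Theorem B

Consider the $C^1$ map
$$(x,a)\longmapsto\big(x,\,u_a(x),\,du_a(x)\big)$$
into the bundle of 1-jets of functions on $S^m$. A linear function $\xi\cdot x$ has arbitrary value and differential at a given point of $S^m$, and these determine $\xi$. So by (4) the map is a local diffeomorphism at each $(x,0)$.

Consequently, at every point $p$ near $\Sigma$ there is a nonempty open set of hyperplanes in $T_pM$, each tangent at $p$ to some $\Sigma_a$ with $a$ small.

If $n\ge4$, then (17) and the Gauss equation show that the sectional curvature at $p$ equals $1$ on an open set of 2-planes. Sectional curvature at $p$ is an analytic function of the plane, so it is identically $1$.

If $n=3$, then (7) and the Codazzi equation show that an open set of unit vectors at $p$ are eigenvectors of $\operatorname{Ric}$. So $\operatorname{Ric}$ is a multiple of $g$ at $p$. Since $R(p)=6$, the sectional curvature is again $1$.

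Thus $\Sigma$ is a totally geodesic sphere in a region of constant curvature $1$, and so it is isometric to $S^m$. By the Jacobi equation, the normal exponential map pulls $g$ back to $dt^2+\cos^2t\,g_\Sigma$ for small $|t|$. This proves Theorem B. ∎

## 6. The global results

### Proof of Theorem C

Let $\mathcal D$ be the set of domains $D$ with $\operatorname{vol}D=\operatorname{vol}\Omega$ whose boundary is totally geodesic, is isometric to $S^m$, and has no bypass. By Theorem B, $\Omega\in\mathcal D$. Also by Theorem B, the boundary of each $D\in\mathcal D$ has a neighbourhood isometric to a tube about a great sphere. We show that
$$U=\bigcup_{D\in\mathcal D}\partial D$$
is open and closed.

*Step 1: bypasses persist under limits and perturbations.* Suppose that $\Sigma_j\to\Sigma_\infty$ in $C^2$, and that all these hypersurfaces are two-sided, embedded, totally geodesic copies of $S^m$. We claim that, for large $j$, $\Sigma_j$ has a bypass if and only if $\Sigma_\infty$ does.

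On each of them $\operatorname{Ric}(\nu,\nu)\ge m$. By continuity of the curvature and the Riccati inequality $\partial_sH\le-\operatorname{Ric}(\partial_s,\partial_s)$, a single $t>0$ serves in the definition of a bypass for $\Sigma_\infty$ and for all large $j$. Moreover $\Sigma_j^{\pm t}\to\Sigma_\infty^{\pm t}$ in $C^1$, and the limits have area less than $\omega$. So for large $j$, $\Sigma_j^{\pm t}$ can be joined to $\Sigma_\infty^{\pm t}$ through hypersurfaces of area less than $\omega$. The claim follows.

*Step 2: $U$ is open.* Let $D\in\mathcal D$. The great spheres close to $\partial D$ in its round tube cover a neighbourhood of $\partial D$. They enclose the same volume as $\partial D$, because all great spheres bisect $S^n$. By Step 1, those close enough to $\partial D$ have no bypass.

*Step 3: $U$ is closed.* Let $D_j\in\mathcal D$, and let $\phi_j:S^m\to\partial D_j$ be isometries. As maps into $M$ they satisfy $\nabla d\phi_j=0$. So a subsequence converges in $C^2$ to a totally geodesic isometric immersion $\phi$.

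Two sheets of $\phi$ cannot meet transversally, since the $\phi_j$ are embeddings. Tangent totally geodesic sheets coincide locally. Thus $\phi$ is a covering, of some degree $d$, of an embedded hypersurface $\Sigma_\infty$. For large $j$, $\partial D_j$ lies in a thin tube about $\Sigma_\infty$ and meets each normal segment transversally in $d$ points.

Suppose that $d\ge2$. The two extreme points on each segment form an open and closed subset of the connected set $\partial D_j$, so $d=2$. The intervals between these pairs of points form a domain with boundary $\partial D_j$, and its volume tends to zero. This domain is $D_j$ or its complement. That is impossible, since both have fixed positive volume.

Hence $d=1$. So $\Sigma_\infty$ bounds the limit of the $D_j$, and this limit lies in $\mathcal D$ by Step 1. Thus $U$ is closed.

*Step 4: conclusion.* We now have $U=M$. So $M$ is locally isometric to $S^n$, and its universal cover is $S^n$. Since $\Sigma$ is embedded, totally geodesic and simply connected, its preimage consists of disjoint great spheres, one for each sheet of the covering. Any two great spheres meet. Hence there is only one sheet, and $M=S^n$. ∎

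### Proof of Theorem A

In Fermi coordinates the doubled metric is $dt^2+g_{|t|}$, and $\partial_tg_t=0$ at $t=0$. So it is $C^{2,1}$ and satisfies $R\ge n(n-1)$. The hypersurface $\Sigma=\partial M$ is equatorial.

Along a bypass, the enclosed volume would vary continuously from less than $\operatorname{vol}M$ to more than $\operatorname{vol}M$. Some domain of volume $\operatorname{vol}M$ would then have boundary area less than $|\partial M|$, contrary to the hypothesis. So there is no bypass. By Theorem C, the double is $S^n$ and $\partial M$ is a great sphere. ∎

### Proof of Corollary D

The component $\Sigma$ satisfies $Q(f)\ge0$ whenever $\int f\,d\mu=0$. If $\Sigma$ is round of radius $r\geq 1$, test with the components of a homothety onto $S^m$. By (1),
$$0\le\tfrac12m(m+1)(r^{-2}-1)|\Sigma|-\int E\,d\mu.$$
In the other case, test with a conformal diffeomorphism onto $S^2$ whose components have mean zero:
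$$0\le12\pi-3|\Sigma|-\int E\,d\mu.$$
In both cases $E\equiv0$ and $\Sigma$ is equatorial.

Let $v$ be the volume of the given region. Let $U$ be the union of all equatorial boundary components of isoperimetric regions of volume $v$. Theorem B applies to each such component. Replacing the component by a nearby great sphere preserves both volume and perimeter. So $U$ is open.

To see that $U$ is closed, we use the standard compactness and regularity theory for isoperimetric regions [Ma, Mor]. A sequence of isoperimetric regions of volume $v$ subconverges to an isoperimetric region $\Omega_\infty$. The boundaries converge in Hausdorff distance, and they converge as single $C^1$ graphs near regular points of $\partial\Omega_\infty$. Tangent cones to $\partial\Omega_\infty$ are area-minimizing boundaries, and a point with a hyperplane as a tangent cone is regular.

Choose an equatorial boundary component of each region in the sequence. As in Step 3, these subconverge to a totally geodesic isometric immersion $\phi$ of $S^m$, whose image lies in $\partial\Omega_\infty$. At a point of the image, the support of any tangent cone contains a hyperplane. The regular set of an area-minimizing boundary in $\mathbb R^n$ is connected [BG], so the cone equals that hyperplane.

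Thus the image of $\phi$ consists of regular points and is a component of $\partial\Omega_\infty$. Since the convergence is single-sheeted there, $\phi$ is an embedding. So $U$ is closed. Hence $U=M$, and Step 4 finishes the proof. ∎

### Proof of Corollary E

Since $b_1(M)=0$, the two-sided hypersurface $\Sigma$ separates $M$. Suppose that $M\ne S^n$. Theorem C gives a bypass from $\Sigma^{-t}$ to $\Sigma^t$.

Let $d$ be the signed distance to $\Sigma$. Since $\Sigma$ is minimal and $\operatorname{Ric}>0$, the Jacobian of the normal exponential map decreases along each normal geodesic up to the cut point. So the set $\{d<s\}$ has perimeter at most $|\Sigma^{-t}|$ for $s\le-t$, and at most $|\Sigma^t|$ for $s\ge t$.

Join these two families of sets by the bypass. The result is a path from $\emptyset$ to $M$ along which the supremum of the perimeter is less than $|\Sigma|$. ∎
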